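\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Asymptotic rigidity of holomorphic maps]{Asymptotic rigidity of holomorphic maps between Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a holomorphic map from the Teichm\"uller space of a closed surface of genus at least three to any finite-dimensional Teichm\"uller space either comes from a covering of surfaces, or slows down every generic Teichm\"uller ray and grafting ray by a definite factor. Neither the factor nor the generic set depends on the map. The main intermediate step is that the maps coming from coverings have no holomorphic perturbations. The proof uses conformal limits of rays and the logarithmic terms that appear when zeros of a quadratic differential collide.
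\end{abstract}

\maketitle

\section{Introduction}

Holomorphic maps between Teichm\"uller spaces do not increase the Teichm\"uller distance $d$ (\cite{Ro}). When the source is the half-plane $\HH$, such a map can lose almost nothing at infinity without being an isometry. Grafting gives natural examples: a grafting ray is a radius of a holomorphic disk (\cite{Mc}), and Gupta proved that it is asymptotic to a Teichm\"uller geodesic ray (\cite{Gu1}, \cite{Gu2}). This paper asks which holomorphic maps defined on the Teichm\"uller space $\T_g$ itself can keep pace with a ray.

A finite unbranched covering $S_h\to S_g$ of closed oriented surfaces defines, by pulling back complex structures, a holomorphic isometric embedding $\T_g\to\T_h$. We call these maps \textit{covering constructions}. Those of degree one are the mapping classes. Let $\T'$ be the Teichm\"uller space of any surface of finite type. Our main result is:

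\begin{thm}[Asymptotic rigidity]\label{thm:main}
Let $g\geq3$. There are a constant $\kappa=\kappa(g,\T')<1$ and a set $\mathcal G\subset\mathcal{ML}$ of full measure with the following property. If a holomorphic map $F:\T_g\to\T'$ is not a covering construction, then
\[
\limsup_{t\to\infty}\frac{d(F(X),F(X_t))}{d(X,X_t)}\leq\kappa
\]
for every $(X,\lambda)\in\T_g\times\mathcal G$, where $X_t$ is the Teichm\"uller ray or the grafting ray determined by $(X,\lambda)$.
\end{thm}

Thus a map that loses a bounded, or even a sublinear, amount of distance along a single generic ray is a covering construction. In the language of the Julia--Carath\'eodory theorem, no other map has a finite angular derivative at a generic boundary point. Likewise, a holomorphic quasi-isometric embedding with multiplicative constant less than $1/\kappa$ is a covering construction, whatever its additive constant.

Royden proved that the automorphisms of $\T_g$ are mapping classes (\cite{Ro}), and Benirschke and Serv\'an proved that holomorphic isometric embeddings are covering constructions (\cite{BS}). We use both theorems. For $\T'=\HH$, Markovic showed that some Teichm\"uller disks are not holomorphic retracts (\cite{Mk}). It follows that almost none are (\cite{GM}), and this is now known in nearly every stratum with an odd zero (\cite{AANZ}). Theorem \ref{thm:main} is deduced from an infinitesimal statement of this kind that is uniform in the map and holds for every target:

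\begin{thm}[Uniform Schwarz lemma]\label{thm:schwarz}
Let $g\geq 3$. There is a continuous mapping class group invariant function $c$ on the unit tangent bundle of $\T_g$, depending on $\T'$, such that $c\leq1$, $c<1$ on an open set of full Masur--Veech measure, and
\[
\|dF(v)\|\leq c(v)
\]
for every unit vector $v$ and every holomorphic $F:\T_g\to\T'$ that is not a covering construction.
\end{thm}

An exceptional set cannot be avoided in either theorem, since the disk of a differential whose zeros all have even order is a holomorphic retract (\cite{Kr}). Our proof gives no explicit value of $\kappa$. The uniformity, and with it the passage to infinity, rests on the following result.

\begin{thm}[Isolation]\label{thm:isol}
For $g\geq3$, each covering construction is an isolated point of the space of holomorphic maps $\T_g\to\T_h$ with the topology of locally uniform convergence.
\end{thm}

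Several ideas come from earlier work. The plan of using the horocycle flow to reach a Strebel differential, making a map linear on the associated polydisk, and then examining the boundary of that polydisk is due to Markovic and Gekhtman--Markovic, who carried it out for functions. Rescaling by automorphisms to produce a forbidden one-parameter group goes back to Frankel (\cite{Fr}), and was applied to Teichm\"uller space by Gupta and Seshadri (\cite{GS}). Our growth estimates follow Forni's method (\cite{Fo}).

\medskip
\textbf{Outline of paper.} Background is collected in \S2. In \S3 we take conformal limits of maps and of rays, and \S4 contains two lemmas on colliding zeros. After the strategy is explained in \S5, Theorem \ref{thm:isol} is proved in \S6, and Theorems \ref{thm:schwarz} and \ref{thm:main} in \S7.

\section{Preliminaries}

\subsection{Teichm\"uller space}
Fix $g\geq3$, and put $\T=\T_g$ and $n=3g-3$. Let $\Mod$ be the mapping class group. We regard Teichm\"uller spaces as bounded domains by the Bers embedding. The half-plane $\HH$, with curvature $-4$, is the Teichm\"uller space of the punctured torus. Since $d$ is the Kobayashi distance and is complete, a sequence of holomorphic maps $\T\to\T'$ that is bounded at one point has a convergent subsequence. A \textit{translate} of $F$ is a map $\psi\circ F\circ\phi$, where $\phi$ and $\psi$ are mapping classes.

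By \cite{BS}, a holomorphic isometric embedding $\T\to\T'$ is a covering construction. In particular there is none if the target surface has punctures.

Let $\pi:Q\T'\to\T'$ be the bundle of nonzero integrable holomorphic quadratic differentials. Let $v_q$ be the unit tangent vector represented by $\bar q/|q|$. The Teichm\"uller norm is strictly convex and $C^1$ on each tangent space, and $q\mapsto\|q\|v_q$ is a homeomorphism onto the set of nonzero tangent vectors (\cite{Ro}, \cite{Ea}).

\subsection{Teichm\"uller disks}
If $q$ has natural coordinates $x+iy$ and $\zeta\in\HH$, let $q_\zeta$ have natural coordinates $x+\zeta y$. The \textit{disk} of $q$ is $D_q(\zeta)=\pi(q_\zeta)$. In the variable $\xi=(i-\zeta)/(i+\zeta)\in\mathbb D$ it is the class of the Beltrami differential $\xi\bar q/|q|$, and we write it as $\Delta_q(\xi)$.

Every holomorphic map $\mathbb D\to\T'$ lifts to a holomorphic family of Beltrami differentials vanishing at $0$. If its derivative has norm one at some point, it is a Teichm\"uller disk (\cite{EKK}).

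The \textit{deficit} of a holomorphic map $F:\T\to\T'$ is
\[
\delta_F(q)=-\log\|dF(v_q)\|\geq0 .
\]
We say that $F$ \textit{preserves} $q$ if $\delta_F(q)=0$. Equivalently, $F\circ D_q=D_{q'}$ for some $q'$. In that case $F^*q'=(\|q'\|/\|q\|)\,q$.

The deficit is a function on each disk. The Teichm\"uller metric has curvature at most $-4$ on holomorphic curves (\cite{Ro}, \cite[Ch.~7]{Ga}), so the hyperbolic Laplacian of $\delta_F$ is at most $4(1-e^{-2\delta_F})\leq8\delta_F$. Hence
\begin{equation}\label{eq:mean}
\text{the mean of $\delta_F$ over the circle of radius $t$ about $q$ is at most }\delta_F(q)\cosh 2t .
\end{equation}

\subsection{Periods}\label{sec:periods}
The periods $P(q)$, which are the integrals of $\sqrt q$ between zeros and punctures, are holomorphic local coordinates on each stratum. The group $GL_2^+(\R)$ acts linearly on them. Let $\Q\subset Q\T$ be the connected open stratum of differentials with simple zeros.

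Let $q$ have simple zeros on a closed surface of any genus. Near $q$, the map $q\mapsto\|q\|v_q$ is a real-analytic diffeomorphism, because the Hessian of $\|q\|^2$ on a fiber is positive definite. So the Teichm\"uller norm is real-analytic near $v_q$. The periods lie in the odd cohomology $H$ of the double cover $\hat X$ on which $\sqrt q$ is defined, and up to a universal constant
\begin{equation}\label{eq:pair}
\langle d\pi(\alpha),\Psi\rangle=\int_{\hat X}\alpha\wedge\frac{\Psi}{\sqrt q}
\end{equation}
for $\alpha\in H$ and every holomorphic quadratic differential $\Psi$ (see \cite{HM}, \cite{Mi}). Thus $d\pi$ identifies $H/H^{1,0}\cong H^{0,1}$ with the tangent space. Put
\[
|d\pi(\alpha)|_q=\|\alpha^{0,1}\|\,\|q\|^{-1/2},
\]
using the Hodge norm. By (\ref{eq:pair}), if $\|q\|=1$ then a Beltrami differential $\nu\in L^2(|q|)$ defines a tangent vector, of $|\cdot|_q$-norm at most a universal multiple of $\|\nu\|_{L^2(|q|)}$.

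We use two facts about $H$ along a disk (\cite{Fo}). The Hodge norm of a fixed class grows by a factor at most $e^t$ in distance $t$. For a holomorphic section $s$ of $H/H^{1,0}$, the function $\log\|s\|$ is subharmonic, and $\|s\|$ is constant only if $s$ is a fixed class that stays of type $(0,1)$.

A \textit{Jacobi field} along $D_q$ is the derivative of a family of Teichm\"uller disks. It has the form $d\pi_{q_\zeta}(\beta_0+\zeta\beta_1)$ with $\beta_0,\beta_1\in H$ real, and it determines $\beta_0+i\beta_1$ up to a real multiple of $P(q)$.

\subsection{Extremal length}\label{sec:ext}
For a measured foliation $\mu$, let $q_\mu(X)$ be the differential on $X$ with horizontal foliation $\mu$. It is unique and continuous in $(X,\mu)$ (\cite{HM}, \cite{Ga}). Its area is $\Ext_\mu(X)$, and Gardiner's formula says that $\partial\Ext_\mu=q_\mu$. If $q$ has unit area and horizontal foliation $\mu$, then
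\begin{equation}\label{eq:ext}
1/\Ext_\mu(D_q(\zeta))=\im\zeta,\qquad \partial(1/\Ext_\mu)=-q_\zeta\ \text{ at }D_q(\zeta).
\end{equation}
The function $1/\Ext_\mu$ is plurisuperharmonic. On a closed surface, $\Ext_\mu$ is real-analytic and strictly plurisubharmonic wherever $q_\mu$ has simple zeros (\cite{LS}, \cite{Mi}). At such a point the Levi form of $1/\Ext_\mu$ is semidefinite and differs from a definite form by one of rank one. By (\ref{eq:ext}), its kernel is exactly the tangent line of the disk of $q_\mu$.

\subsection{Strebel differentials}\label{sec:strebel}
A \textit{Strebel differential} is a union of horizontal cylinders, with all zeros and punctures on their boundaries. Its periods are the lengths $e$ of the horizontal saddle connections, together with the holonomy $w_j\in\HH$ of one saddle connection crossing each cylinder. We may vary the $w_j$ freely in $\HH$, and vary $e$ slightly subject to its linear relations, and we again obtain Strebel differentials. The horocycle orbit of any differential accumulates in moduli space on a Strebel differential (\cite{SW}; see also \cite[\S2]{GM}).

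\medskip
\textbf{The model family.} Choose a pants decomposition $\gamma_1,\dots,\gamma_n$ of $S_g$ whose dual graph has no loops or multiple edges. This is possible since $g\geq3$. For $a\in\R^n$ near $\one=(1,\dots,1)$ and $w\in\HH^n$, let $q(a,w)\in\Q$ be the Strebel differential with cylinders $C_i$ around $\gamma_i$, of circumference $a_i$ and crossing holonomy $w_i$. The spine of each pair of pants is a theta graph with edge lengths $(a_i+a_j-a_k)/2$, and $(a,w)$ are period coordinates.

Each boundary circle of $C_i$ contains two zeros. So the saddle connections that cross $C_i$ once, which we call \textit{rungs}, have holonomies
\[
w_i+\{0,\,-e,\,e',\,e'-e\}+\mathbb Za_i ,
\]
where $e$ and $e'$ are edge lengths in the two adjacent pairs of pants. Fix $a^0$ near $\one$ such that $e\neq e'$ and $e+e'\neq a_i$ for every $i$, and always take $a$ close to $a^0$. Then distinct rungs of $C_i$ have distinct holonomies. Every horizontal saddle connection is a difference of two rungs.

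Suppose that $w_i$ varies so that the holonomy of one rung tends to $0$. Then $C_i$ collapses, exactly two zeros collide, and $q(a,w)$ converges in $Q\T$ to a differential with one double zero. The convergence holds because a differential depends continuously on its two foliations (\cite{GaM}).

\subsection{Teichm\"uller rays}\label{sec:flow}
Let $g_t=\mathrm{diag}(e^t,e^{-t})$. Then $\pi(g_tq)=D_q(ie^{-2t})$ is the Teichm\"uller ray determined by the vertical foliation of $q$. Let $m$ be Lebesgue measure in period coordinates on $\Q$. On each level set of the area, modulo any finite-index subgroup of $\Mod$, the induced measure is finite and $g_t$ is mixing (\cite{Ma2}, \cite{Ve}).

A \textit{box} is a small compact set $\{\re P\in B_1,\ \im P\in B_2\}\subset\Q$, where $B_1$ and $B_2$ are balls. Its \textit{plaques} are the sets on which $\im P$ is fixed. The differentials in a plaque have the same horizontal foliation, and the interior of a plaque projects onto an open subset of $\T$.

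\begin{lem}\label{lem:plaque}
For a box $\mathcal B$ and a compact set $K_0\subset\Q$, there is a rotation-invariant compact set $K_1\subset\Q$ such that, for $t\geq0$, every plaque of $\Mod\cdot\mathcal B$ that meets $g_tK_0$ lies in $g_tK_1$.
\end{lem}

\begin{proof}
Two points of a plaque have a common triangulation by saddle connections. The piecewise affine map between them has derivatives $\left(\begin{smallmatrix}1+x&y\\0&1\end{smallmatrix}\right)$ with $x,y$ small. Applying $g_{-t}$ replaces $y$ by $e^{-2t}y$. So the two surfaces remain $2$-bi-Lipschitz, by a map that respects the markings and the zeros.
\end{proof}

\subsection{Coverings}\label{sec:cover}
Let $\iota:\T\to\T_h$ come from a regular covering with deck group $G$, and write $\tilde q$ for the lift of $q$. Call an element of a representation of $G$ \textit{normal} if its average over $G$ is zero. The normal tangent vectors along $\iota$ form a holomorphic bundle $N$ over $\T$, complementary to the image of $d\iota$. Under $d\pi_{\tilde q}$ they correspond to normal cohomology classes. For a section $W$ of $N$ we abbreviate $|W(\pi q)|_{\tilde q}$ to $|W|_q$. The mapping classes that lift to the cover form a finite-index subgroup $\Gamma\subset\Mod$, and their lifts act on $N$.

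\section{Conformal limits}

\subsection{Plumbing}\label{sec:plumb}
Let $S$ be the space of marked noded surfaces obtained from $\T'$ by pinching $l$ curves. It is a product of Teichm\"uller spaces of punctured surfaces. Choose local coordinates at the nodes that vary holomorphically over $S$; they can be prescribed at one point. Opening the nodes with parameters $e^{2\pi iz_j}$ gives a holomorphic embedding $\Pi(z,s)$ into $\T'$ of an open subset of $\HH^l\times S$. For each compact $K\subset S$, this subset contains $\{\im z_j>C_K\}\times K$ for some $C_K$.

A sequence in $\T'$ has conformal limit $s\in S$ exactly when it is eventually of the form $\Pi(z^k,s^k)$, with $s^k\to s$ and all $\im z^k_j\to\infty$. See \cite{EM} and \cite{HK} for these facts. By compactness of quasiconformal maps, a second sequence within distance $r$ of the first has a subsequence with a conformal limit in $S$ within distance $r$ of $s$.

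\subsection{Limits of maps}

\begin{lem}\label{lem:limit}
Let $F_k:\T\to\T'$ be holomorphic, let $q_k\to q$, and suppose that $\delta_{F_k}(q_k)\to0$. Then $q$ is preserved either by a limit of translates of the $F_k$, or by a holomorphic map to the Teichm\"uller space of a punctured surface, of dimension at most $\dim\T'$.
\end{lem}

\begin{proof}
Put $X=\pi(q)$. If $F_k(X)$ has a subsequence that is bounded in moduli space, the first alternative holds. Otherwise, after composing with mapping classes and passing to a subsequence, $F_k(X)$ has a conformal limit $s_0$ in some $S$. On each compact subset of $\T$ we eventually have $F_k=\Pi(z^k,s^k)$. Along a subsequence, $s^k$ converges to a map $s:\T\to S$, and the functions
\[
\bigl(z_j^k-\re z_j^k(X)\bigr)/\im z_j^k(X)
\]
converge to maps $h_j:\T\to\HH$.

For any ball $U\subset S$ about $s_0$, the map $\Pi$ does not increase the Kobayashi metric of a product $\{\im z_j>C\}\times U$. Let $k\to\infty$, and then let $U$ exhaust $S$. We obtain
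\[
1\leq\max\bigl(\|ds(v_q)\|,\|dh_1(v_q)\|,\dots,\|dh_l(v_q)\|\bigr).
\]
So some $h_j$, or some component of $s$, preserves $q$.
\end{proof}

\subsection{Limits of Teichm\"uller rays}
Along the disk of $q\in\Q$, a holomorphic section of $N$ has the form $d\pi(s(\zeta))$, where $s$ is a holomorphic section of $H/H^{1,0}$ for the cover.

\begin{lem}\label{lem:mass}
There are a nonempty open set $O\subset\Q$ and $c_0>0$ such that, for $q\in O$ and $s\not\equiv0$, the Laplacian of $\log\|s\|$ has mass at least $c_0$ in the ball of radius one about $\zeta=i$.
\end{lem}

\begin{proof}
Let $q^*=q(a,w)$, where the entries of $a$, $\re w$ and $\im w$ are algebraically independent. If the lemma fails for every neighborhood of $q^*$, there are $q_k\to q^*$ and sections $s_k$ whose masses tend to zero. Multiply $s_k$ by a nonvanishing holomorphic function so that $\log\|s_k\|$ is a Green potential on the ball. These potentials are nonpositive and tend to $0$ in $L^1$. So a subsequence of $s_k$ converges to a section of norm one. This section is a fixed class $\alpha\neq0$, and by analyticity its Hodge norm is constant on the whole disk of $q^*$.

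Let $\sigma$ be a rung of $C_i$. By algebraic independence, a saddle connection parallel to $\sigma$ crosses no cylinder other than $C_i$. As $C_i$ is not adjacent to itself, it is a rung with the same holonomy, and so equals $\sigma$.

Rotate $\sigma$ to be vertical, and stretch horizontally by $e^{2t}$. The minimum length of the other saddle connections tends to infinity. Seen from $\sigma$, the surfaces converge to a half-plane surface made of four half-planes, as in \cite[\S5.3]{Gu2}. Hence $\sigma$ is surrounded, inside a disk, by annuli whose moduli $M_t$ tend to infinity. These annuli lift to the double cover $\hat X$ of the covering surface. The length--area inequality gives $|\alpha(\tilde\sigma)|^2\leq C\|\alpha\|^2/M_t$ for each lift $\tilde\sigma$ of $\sigma$. So $\alpha$ vanishes on all lifts of rungs. These generate the odd homology, which is a contradiction.
\end{proof}

\section{Colliding zeros}

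\subsection{A collapsing family}

\begin{lem}\label{lem:log}
Let $q(w)\in Q\T'$, $w\in\HH$, be Strebel differentials with fixed lengths $e$ and crossing holonomies $r_jw+b_j$, where $r_j\geq0$ and $\im b_j\geq0$. Write their periods as $P_0+wP_1$. Suppose that $q(w)\to q_0\in Q\T'$ as $w\to0$. Then there are an integer $M\geq1$, an analytic germ $\mathcal Y\subset\C\times Q\T'$ at $(0,q_0)$, a holomorphic map $\widetilde P(s,q)$ on $\mathcal Y$, and a vector $R$, such that:
\begin{enumerate}
\item For small $w$, $(w^{1/M},q(w))\in\mathcal Y$. If $(w^{1/M},q)\in\mathcal Y$ and $q$ is close to $q(w)$, then $q$ lies in the stratum of $q(w)$ and has periods $\widetilde P(w^{1/M},q)+R\,w\log w$.
\item The point $(0,q_0)$ is isolated in its fiber of the map $(s,\widetilde P)$.
\item The entries of $2\pi iR$ are rational combinations of the entries of $P_1$. In particular they are real.
\end{enumerate}
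The integer $M$ may be replaced by any multiple.
\end{lem}

\begin{proof}
Consider a singular point (a zero or a puncture) of $q_0$, of order $k\geq-1$. Near it, every $q$ close to $q_0$ equals $p(t)dt^2$ in a coordinate that depends holomorphically on $q$ (\cite[\S3]{HM}). At an unmarked zero, $p=t^k+c_{k-2}t^{k-2}+\dots+c_0$. At a puncture, the same result on the local double cover gives $p=t^k+c_{k-1}t^{k-1}+\dots+c_{-1}t^{-1}$. Let $p_w$ correspond to $q(w)$. We claim that for a fixed $p_*$,
\begin{equation}\label{eq:scale}
p_w(t)=\tau^kp_*(t/\tau),\qquad\tau=w^{2/(k+2)} .
\end{equation}

Fix a small $y_0>0$. The singular points of $q(iy_0)$ in the coordinate disk are joined by a tree of saddle connections, too short to cross a cylinder with $\im b_j>0$. On the other cylinders, the passage from $q(iy_0)$ to $q(iy)$ is the linear map $\mathrm{diag}(1,y/y_0)$. So these saddle connections persist and do not lengthen as $y\to0$. They are shorter than every saddle connection of $q_0$, so their lengths tend to zero. Therefore $P_0$ vanishes on them, and every integral of $\sqrt{p_w}\,dt$ between singular points is a constant multiple of $w$.

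It follows that
\[
f(t)=p_w^{-1/2}\int^t(w\partial_w-1)\sqrt{p_w}\,dt
\]
does not depend on the path or on the singular point at which it starts. It is entire, it vanishes at the puncture if there is one, and it is asymptotic to $-2t/(k+2)$ at infinity. It satisfies $w\partial_wp_w=2p_w+2f'p_w+fp_w'$. At an unmarked zero, the coefficient of $t^{k-1}$ shows that $f(0)=0$. So in both cases $f=-2t/(k+2)$, and the equation integrates to (\ref{eq:scale}).

Choose $M$ so that every $\tau$ is a power of $s=w^{1/M}$. Let $\mathcal Y$ be the set of $(s,q)$ for which the local expressions of $q$ are given by (\ref{eq:scale}). Fix a base point $t_0$ on the boundary of each coordinate disk. Every period is an integer combination of integrals outside the disks, which are holomorphic in $q$ near $q_0$, and of integrals from a singular point to $t_0$. Expanding $\sqrt{p_*}$ at infinity shows that an integral of the second kind equals
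\[
w\int^{t_0/\tau}\sqrt{p_*}\,dt=(\text{a holomorphic function of }s)-\frac{2\rho}{k+2}\,w\log w .
\]
Here $\rho$ is the coefficient of $1/t$ in $\sqrt{p_*}$, which is zero for odd $k$. For even $k$, the number $2\pi i\rho w$ is the period of a loop around the disk. This defines $\widetilde P$ and $R$, and proves (1) and (3). When $s=0$, the differential $q$ lies in the stratum of $q_0$, and $\widetilde P(0,q)$ determines its periods there. This proves (2).
\end{proof}

\textit{Remark.} Apply the lemma to the model family as $w_i\to0$. There is one disk with a logarithmic term, with $k=2$ and $\rho\neq0$. The curves $\gamma_j$, $j\neq i$, avoid this disk. The curve $\gamma_i$ passes once between the two zeros, so its two logarithmic terms add, as in $\int_{-1}^1\sqrt{t^2+\epsilon}\,dt$. Hence the $a_j$-component of $R$ is nonzero exactly when $j=i$.

\subsection{Polynomial normal fields}

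\begin{lem}\label{lem:poly}
In the setting of \S\ref{sec:cover}, let $W$ be a holomorphic section of $N$ over $\T$. Suppose that on the model family
\[
f(P)\,W(\pi q)=d\pi_{\tilde q}\bigl(\Lambda(P)\bigr),\qquad P=(a,w),
\]
where $f$ is a polynomial and $\Lambda$ is a polynomial with values in the normal classes. Then $\Lambda=0$.
\end{lem}

\begin{proof}
Let the holonomy $P(\sigma)$ of a rung tend to zero along the imaginary axis. Its lifts $\tilde\sigma_j$ shrink to the points $x_j$ of one fiber of the covering. Pair the identity with a holomorphically varying quadratic differential $\Psi$ on the cover. The left side stays bounded. By (\ref{eq:pair}), the bilinear relations and the Picard--Lefschetz formula, the right side is
\[
\log P(\sigma)\sum_jc_j\,\Lambda(\tilde\sigma_j)\,\Psi(x_j)+O(1),\qquad c_j\neq0 .
\]
The values $\Psi(x_j)$ can be chosen freely by Riemann--Roch, since $|G|(4g-5)>|G|(2g-2)$. So each polynomial $\Lambda(\tilde\sigma_j)$ vanishes at the limit point. Such limit points are Zariski dense in the hyperplane $\{P(\sigma)=0\}$, so it vanishes on that hyperplane.

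Let $\tilde C$ be a cylinder of degree $r$ over $C_i$, with core $\tilde\gamma$ and a rung $\tilde\sigma$. For every integer $k$, the class $\tilde\sigma+k\tilde\gamma$ is a rung of $\tilde C$ with holonomy $P(\sigma)+kra_i$. So the polynomial $ra_i\Lambda(\tilde\sigma)-P(\sigma)\Lambda(\tilde\gamma)$ vanishes on infinitely many hyperplanes, and is zero. Thus the ratio of $\Lambda$ to the holonomy is the same rational function for all rungs of $\tilde C$, and hence for its boundary saddle connections. The cover is connected, so this ratio is the same for all cylinders. Then $\Lambda(P)$ is a multiple of the $G$-invariant class $P(\tilde q)$. Being normal, it is zero.
\end{proof}

\section{Strategy of the proof}

A map close to a covering construction $\iota$ differs from it by a tangential displacement $V$ and a normal displacement $W$. The Schwarz lemma constrains $V$ to first order, but $W$ only to second order. Theorem \ref{thm:isol} takes four steps.

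\textit{Step 1.} No nonzero holomorphic vector field on $\T$ contracts the Teichm\"uller metric.

\textit{Step 2.} Consequently $V$ and the deficit are at most quadratic in $W$. If $\iota$ is not isolated, we obtain a compact family of nonzero normal fields.

\textit{Step 3.} Along rays, the deficit grows on average at most like $e^{2t}$, while Lemma \ref{lem:mass} makes $|W|^2$ grow faster. So some field in the family has zero deficit on a plaque.

\textit{Step 4.} Rescaling this field by a pseudo-Anosov map makes it polynomial, against Lemma \ref{lem:poly}.

\medskip
For Theorem \ref{thm:schwarz} we then show that only covering constructions preserve one particular differential of the model family.

\textit{Step 5.} A limit of translates of such a map is affine in the variables $w$.

\textit{Step 6.} By Lemma \ref{lem:log}, collapsing $C_i$ frees the circumference $a_i$. So the limit is linear in all the periods.

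\textit{Step 7.} By continuation it is an isometric embedding.

Compactness and the ergodicity of the Teichm\"uller flow then finish the proof.

\section{Proof of Theorem \ref{thm:isol}}

Fix a closed ball $B\subset\T$. At any $X\in\T$, the differentials in $\Q$ whose disks meet the interior of $B$ form a nonempty open set, and so span the cotangent space. Estimates on a compact subset of $\T$ can therefore be proved along a compact family of compact pieces of disks, centered in the interior of $B$. We call these \textit{test disks}.

\subsection{Step 1: Contracting vector fields}
For a holomorphic vector field $V$ and $q\in\Q$, let $\ell_q(V)$ be the rate at which the flow of $V$ decreases the norm of $v_q$. If $q$ has unit area and horizontal foliation $\mu$, put
\[
p(\zeta)=2i\,\partial(1/\Ext_\mu)(V)\quad\text{at }D_q(\zeta).
\]
By (\ref{eq:ext}), $p$ is holomorphic, and $p\,\partial_\zeta$ is the projection of $V$ to the disk along $\ker q_\zeta$. We write the same field as $\hat p\,\partial_\xi$. The derivative of the distance between two points of the disk depends only on such projections (\cite{Ea}). So along the disk, $\ell(V)$ is the corresponding rate for $\hat p\,\partial_\xi$ in the hyperbolic metric:
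\begin{equation}\label{eq:ell}
-\ell(V)=\re\Bigl(\hat p'+\frac{2\bar\xi\,\hat p}{1-|\xi|^2}\Bigr).
\end{equation}
Call $V$ \textit{contracting} if $\ell_q(V)\geq0$ for all $q\in\Q$.

\begin{prop}\label{prop:field}
A contracting holomorphic vector field on $\T$ is zero.
\end{prop}

\begin{proof}
Suppose that $V\neq0$ is contracting. On each disk, $\hat p\,\partial_\xi$ does not increase the distance from $0$ to $\xi$. This says that $\re(\hat p(\xi)\bar\xi)\leq(1-|\xi|^2)\re(\hat p(0)\bar\xi)$, and so
\begin{equation}\label{eq:herg}
\re\frac{\hat p(\xi)-\hat p(0)}{\xi}\leq|\hat p(0)| .
\end{equation}
The Borel--Carath\'eodory inequality on test disks gives $\|V\|_K\leq C_K\|V\|_B$ for compact $K$. So the contracting fields with $\|V\|_B=1$ form a compact set. The cone of contracting fields is $\Mod$-invariant.

Put $\eta(q)=\min(1,|p'(i)|/|p(i)|)$, with $0/0=0$, and extend $\eta$ to all areas by scaling. By (\ref{eq:herg}), on each disk $\hat p$ is either zero or has finite nonzero nontangential limits almost everywhere. Cauchy's estimate and Fubini's theorem give $\eta(g_tq)\to0$ for almost every $q$.

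Fix a box $\mathcal B$. By mixing, the plaques of $\Mod\cdot\mathcal B$ that meet $g_t\mathcal B$ have total measure bounded below for large $t$. By Lemma \ref{lem:plaque}, the integral of $\eta$ over their union is at most $\int_{K_1}\eta\circ g_t\,dm$, which tends to zero. So there are plaques on which the mean of $\eta$ tends to zero. Move them into $\mathcal B$, normalize the translated fields and take a limit. We obtain a nonzero contracting field, again called $V$, with $p'(i)=0$ on a whole plaque.

Let $\mu$ be the horizontal foliation of this plaque, and put $\Phi=\partial(1/\Ext_\mu)(V)$. Then $\Phi$ is constant on the disk of each interior point of the plaque. Hence there is a continuous function $c$, on an open set $U\subset\mathcal{PMF}$, such that $\Phi(X)=c(\lambda)$ whenever the vertical foliation $\lambda$ of $q_\mu(X)$ lies in $U$.

We may assume that $\Phi$ is constant on an open set where $q_\mu$ has simple zeros. This is clear if $c\equiv0$. Otherwise choose a pseudo-Anosov $\psi$ with three-pronged singularities (\cite{MS}), and conjugate it so that its attracting foliation $\lambda^+$ lies in $U$ and $c(\lambda^+)\neq0$. Projectively, $\psi^{-k}\mu$ tends to the repelling foliation $\lambda^-$. For fixed $X$, the vertical foliations of $q_{\psi^{-k}\mu}(X)$ converge projectively to a foliation other than $\lambda^-$. So their images under $\psi^k$ tend to $\lambda^+$, and $\Phi(\psi^kX)\to c(\lambda^+)$. Replace $\mu$ by $\lambda^-$, and $V$ by a limit of the normalized fields $(\psi^k)^*V$. Now $\Phi$ is constant on all of $\T$, and $q_\mu$ has simple zeros everywhere.

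Applying $\bar\partial$ to $\Phi$ shows that $V$ lies in the kernel of the Levi form of $1/\Ext_\mu$. By \S\ref{sec:ext}, $V=2i\Phi\,\partial_\zeta$ on the open set. If $\Phi=0$ there, then $V=0$, which is false. So $\Phi$ is a nonzero constant on all of $\T$. The disks of the differentials $q_\mu$ foliate $\T$, and $\partial_\zeta$ is then a holomorphic vector field on $\T$. Its flow $\zeta\mapsto\zeta+t$, $t\in\R$, is a nontrivial one-parameter group of automorphisms. This contradicts Royden's theorem.
\end{proof}

\subsection{Step 2: Linearization}
Suppose that a covering construction $\iota$ is not isolated. After composing with a further covering construction, we may assume that the covering is regular.

\begin{lem}\label{lem:stab}
Let $K\subset Q\T_h$ be a compact set of unit-area differentials with simple zeros. There are $r,C>0$ such that, if $f:\mathbb D\to\T_h$ is holomorphic and $f'(0)=e^{-\delta}v_q$ with $q\in K$, then $|f(\xi)-\Delta_q(\xi)|\leq C\sqrt\delta$ for $|\xi|\leq r$.
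\end{lem}

\begin{proof}
Lift $f$ to Beltrami differentials $\xi\phi_\xi\,\bar q/|q|$. Then $\|\phi_\xi\|_\infty\leq1$ and $\int\phi_0|q|=e^{-\delta}$. Harnack's inequality gives
\begin{equation}\label{eq:harn}
\int|1-\phi_\xi|^2|q|\leq2\int\re(1-\phi_\xi)|q|\leq2\delta\,\frac{1+|\xi|}{1-|\xi|}.
\end{equation}
Since the zeros are simple, $|q|^{-3/2}$ is locally integrable. So $1-\phi_\xi$ has norm $O(\sqrt\delta)$ in $L^{6/5}$ of a smooth area form.

Let $f^\nu$ be the quasiconformal map with Beltrami differential $\nu$. The derivative of $\nu\mapsto[\nu]\in\T_h$, paired with $\Psi$, is
\begin{equation}\label{eq:bers}
\dot\nu\longmapsto\int\dot\nu\,(\Psi\circ f^\nu)\,(\partial f^\nu)^2 .
\end{equation}
By the $L^p$ theory of the Beltrami equation (\cite{Ah}), if $r$ is small and $\|\nu\|_\infty\leq r$, then $\partial f^\nu$ is bounded in $L^{12}$. It also varies continuously in $L^{12}$ under convergence of $\nu$ in measure. Integrate (\ref{eq:bers}) along the segment between the two Beltrami differentials and apply H\"older's inequality.
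\end{proof}

On any given compact set, a map $F$ close enough to $\iota$ can be written in Bers coordinates as
\[
F(X)=\iota\bigl(X+V_F(X)\bigr)+W_F(X),
\]
where $V_F$ is a small holomorphic vector field and $W_F$ is a small holomorphic section of $N$. The first variation of the norm along a section of $N$ vanishes, because it is linear and $G$-invariant. So, locally uniformly on $\Q$ and in terms of local $C^1$ norms,
\begin{equation}\label{eq:taylor}
\delta_F(q)=\ell_q(V_F)+O\bigl(|V_F|^2+|W_F|^2\bigr).
\end{equation}
Put $\varrho_F^2=\|V_F\|_B+\|W_F\|_B^2$.

\begin{lem}\label{lem:size}
For each compact $K\subset\T$ there is $C$ such that every holomorphic $F:\T\to\T_h$ close enough to $\iota$ satisfies
\[
\|W_F\|_K\leq C\varrho_F,\qquad\|V_F\|_K\leq C\varrho_F^2,\qquad\varrho_F\leq C\|W_F\|_B .
\]
\end{lem}

\begin{proof}
Write $\varrho=\varrho_F$. At the center of a test disk, the $1$-jets of $F$ and $\iota$ differ by $O(\varrho)$, and $\delta_F=O(\varrho^2)$ by (\ref{eq:taylor}). By (\ref{eq:mean}), the integral of $\delta_F$ over the test disk is $O(\varrho^2)$. So any point can be approached by a chain of boundedly many points, with consecutive distances less than $r/2$, at each of which $\delta_F=O(\varrho^2)$.

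Apply Lemma \ref{lem:stab} at these points in turn. By Cauchy's estimates, and the smooth dependence of a Teichm\"uller disk on its tangent vector, the bound $O(\varrho)$ on the difference of the $1$-jets along the disk passes from each point to the next. Hence $V_F$ and $W_F$ are $O(\varrho)$ on every compact set.

Now (\ref{eq:taylor}) shows that $\ell(V_F)$ has $L^1$ norm $O(\varrho^2)$ on test disks. Write $\hat p=\sum b_k\xi^k$ for the projection of $V_F$. For $k\geq3$, the Fourier coefficient of (\ref{eq:ell}) of frequency $k-1$ on the circle $|\xi|=x$ is
\[
\tfrac12\,b_k\,x^{k-1}\bigl(k+2x^2/(1-x^2)\bigr).
\]
So $|b_k|x^k=O(\varrho^2)$ for any fixed $x<1$. The coefficients $b_0,b_1,b_2$ are $O(\varrho^2)$ by the definition of $\varrho$. This proves the second bound.

If the third bound failed along a sequence $F_k\to\iota$, then $W_{F_k}/\varrho_{F_k}$ would tend to zero on $B$, and hence locally uniformly. A subsequence of $V_{F_k}/\varrho_{F_k}^2$ would converge to a nonzero field. By (\ref{eq:taylor}) this field would be contracting, against Proposition \ref{prop:field}.
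\end{proof}

Let $\mathcal C$ be the set of locally uniform limits $(W,\delta)$ of pairs $(t_kW_{F_k},\,t_k^2\delta_{F_k})$, where $F_k\to\iota$ and $t_k\to\infty$. Here $W$ is a holomorphic section of $N$, and $\delta\geq0$ is a continuous function on $\Q$ satisfying (\ref{eq:mean}). The set $\mathcal C$ is closed. It is invariant under lifts of $\Gamma$ and under $(W,\delta)\mapsto(tW,t^2\delta)$ for $t>0$. By Lemma \ref{lem:size} and Taylor's formula, its elements with $\|W\|_B=1$ form a nonempty compact set.

\begin{lem}\label{lem:rep}
Let $(W,\delta)\in\mathcal C$. If $\delta(q)=0$, then $W$ is a Jacobi field along the disk of $\tilde q$. For $q$ in a compact subset of $\Q$ and $t\geq0$,
\[
|W|_{g_tq}\leq Ce^{3t}\|W\|_B ,
\]
with $C$ independent of $(W,\delta)$.
\end{lem}

\begin{proof}
Scale $q$ so that $\tilde q$ has unit area. Apply the proof of Lemma \ref{lem:stab} to $f_k=F_k\circ\Delta_q$, obtaining unit-area differentials $q_k'$ and functions $\phi^k_\xi$. Identify the surfaces $\pi(q_k')$ with $\pi(\tilde q)$ by diffeomorphisms tending to the identity.

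Along a subsequence, $t_k(\Delta_{q'_k}-\Delta_{\tilde q})$ converges to a Jacobi field $J$, whose classes $\beta_0,\beta_1$ are $O(\|W\|_B)$. By (\ref{eq:harn}), we may also assume that $t_k(\phi^k_\xi-1)$ converges weakly in $L^{6/5}$ to a family $u_\xi$. This family is holomorphic in $\xi\in\mathbb D$, and
\[
\int|u_\xi|^2|\tilde q|\leq2\delta(q)\,\frac{1+|\xi|}{1-|\xi|}.
\]
Passing to the limit in (\ref{eq:bers}) shows that, for $|\xi|\leq r$, the vector $W-J$ is the derivative of $\nu\mapsto[\nu]$ at $\xi\bar{\tilde q}/|\tilde q|$ in the direction $\xi u_\xi\bar{\tilde q}/|\tilde q|$.

On the surface $\Delta_{\tilde q}(\xi)$ this derivative is represented by a Beltrami differential of modulus $|\xi u_\xi|/(1-|\xi|^2)$. So it is defined for all $\xi\in\mathbb D$, and approximation by bounded functions shows that it is holomorphic. The identity therefore holds on the whole disk. Both assertions now follow from \S\ref{sec:periods}, with $\xi=\tanh t$.
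\end{proof}

\subsection{Step 3: Vanishing of the deficit}

\begin{prop}\label{prop:zero}
For every plaque $\mathcal P_0$ there is $(W,\delta)\in\mathcal C$ with $W\neq0$ and $\delta=0$ on $\mathcal P_0$.
\end{prop}

\begin{proof}
Suppose not. By compactness, $\mathcal P_0$ lies in a box $\mathcal B$ such that $\|W\|_B^2\leq C\int_{\mathcal P}\delta$ for every plaque $\mathcal P$ of $\mathcal B$ and every $(W,\delta)\in\mathcal C$. Fix one element with $W\neq0$. Let $K_0\subset\Q$ be a rotation-invariant compact set of positive measure, all of whose areas occur in the interior of $\mathcal B$. Let $M(t)$ be the mean of $\log|W|_{g_tq}$ over $q\in K_0$. It is finite, since $\log|W|$ is locally integrable. We estimate it in two ways.

\textit{Upper bound.} If $g_tq\in\phi\mathcal B$ with $\phi\in\Gamma$, put $A_t(q)=\|\phi^*W\|_B$, taking the maximum over the boundedly many such $\phi$ and their lifts. Otherwise put $A_t(q)=0$. Lemma \ref{lem:plaque} and (\ref{eq:mean}) give
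\[
\int_{K_0}A_t^2\,dm\leq C\int_{K_1}\delta\circ g_t\,dm\leq Ce^{2t}.
\]
By the Borel--Cantelli lemma, almost every $q\in K_0$ has $A_t(q)\leq te^t$ for all large integers $t$. By the ergodic theorem, the gaps between the integer times at which $g_tq\in\Gamma\mathcal B$ are $o(t)$. Applying Lemma \ref{lem:rep} to $\phi^*W$ across these gaps, we find that
\[
\limsup_{t\to\infty}t^{-1}\log|W|_{g_tq}\leq1
\]
almost everywhere. The same lemma bounds $t^{-1}\log|W|_{g_tq}$ from above uniformly for $t\geq1$. Fatou's lemma gives $M(t)\leq t+o(t)$.

\textit{Lower bound.} Almost every disk has $W\not\equiv0$. On it, $\log|W|$ equals $\log\|s\|-\frac12\log\im\zeta$ plus a constant. So its hyperbolic Laplacian is $2+\theta$, where $\theta\geq0$ is the measure in Lemma \ref{lem:mass}. The set $O$ of that lemma may be taken invariant under $\C^*$.

By mixing, on average over $q\in K_0$, a definite fraction of a large ball in the disk of $q$ lies in $\Gamma O$. So the mean density of $\theta$ in the ball of radius $t$ is at least some $c_1>0$ for large $t$. The ratio of the area of this ball to its perimeter is $\frac12\tanh t$. Green's formula gives $M(t)\geq(1+c_1/2)\,t-O(1)$. This contradicts the upper bound.
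\end{proof}

\subsection{Step 4: Conclusion}
Choose a pseudo-Anosov $\psi\in\Gamma$ whose axis has a unit-area differential in $\Q$, with periods $\alpha_0+i\mu$. Let $H_0$ be the real symplectic complement of the span of $\alpha_0$ and $\mu$. For small $x\in H_0$ and $\zeta\in\HH$, let $X(x,\zeta)$ be the surface with periods $\alpha_0+x+\zeta\mu$. These points fill an open subset of $\T$.

Let $L>1$ be the stretch factor. After possibly replacing $\psi$ by its inverse,
\[
\psi X(x,\zeta)=X(Ax,L^{-2}\zeta),
\]
where $A$ is $\pm L^{-1}$ times the action of $\psi$ on $H_0$. All eigenvalues on $H_0$ have modulus less than $L$ (\cite{Fo}), so $A$ is an invertible contraction in a suitable norm.

By Proposition \ref{prop:zero} and Lemma \ref{lem:rep}, there is $(W,\delta)\in\mathcal C$ with $W\neq0$ and
\begin{equation}\label{eq:jac}
W(X(x,\zeta))=d\pi\bigl(\beta_0(x)+\zeta\beta_1(x)\bigr).
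\end{equation}
We may take $\beta_0$ and $\beta_1$ normal. They are then determined by $W$ through an injective linear system that depends analytically on $x$, so they are real-analytic.

Pulling $W$ back by $\psi^k$ replaces $\beta=(\beta_0,\beta_1)$ by $\beta^k(x)=T^k\beta(A^kx)$, for a fixed invertible linear map $T$. The lowest nonzero Taylor term of $\beta^k$ has norm at least $C^{-k}$. The sum of the terms of degree above $j$ is $O(\|T\|^k\|A\|^{kj})$. For a fixed large $j$, the second quantity is negligible compared with the first. So suitable multiples of $\beta^k$ have a subsequence converging to a nonzero polynomial.

The corresponding fields converge to a nonzero limit on an open set. By the compactness property of $\mathcal C$, they converge on $\T$. Thus we may assume that $\beta$ is a nonzero polynomial in (\ref{eq:jac}).

Extend $\beta_0(x)+\zeta\beta_1(x)$ to a rational function $\Lambda(P)/f(P)$ of the periods, homogeneous of degree one. The identity $f(P)\,W(\pi q)=d\pi_{\tilde q}(\Lambda(P))$ is holomorphic and holds for real $x$, so it holds on an open subset of $\Q$. Continue it along a path in $\Q$ to the model family. Lemma \ref{lem:poly} gives $\Lambda=0$, a contradiction. This proves Theorem \ref{thm:isol}.\qed

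\section{Proofs of Theorems \ref{thm:schwarz} and \ref{thm:main}}

Put $q^0=q(a^0,ia^0)$. For $z\in\HH^n$, let $E(z)$ be the surface of $q(a^0,w)$ with $w_i=a^0_iz_i$. Then $E$ is holomorphic, $E(\zeta\one)=D_{q^0}(\zeta)$, and adding $1$ to $z_i$ is a Dehn twist.

\subsection{Step 5: An affine limit}

\begin{prop}\label{prop:affine}
If $F:\T\to\T'$ preserves $q^0$, then some limit of translates of $F$ satisfies
\[
F(E(z))=E'(Az+b'),\qquad z\in\HH^n .
\]
Here $E'(z')$ is the surface of a Strebel differential with fixed horizontal lengths, circumferences $c_j$ and crossing holonomies $c_jz'_j$. The vector $b'$ is real, and $A$ is a nonnegative matrix with no zero row.
\end{prop}

\begin{proof}
Write $F\circ D_{q^0}=D_{q'}$ with $\|q'\|=1$. Precomposing $F$ with the product of the Dehn twists moves $q'$ by time one along its horocycle. By \S\ref{sec:strebel}, after passing to a limit of translates, $q'$ is Strebel. Let $\mu$ be its horizontal foliation and $E'$ its family. Then
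\[
F(E(\zeta\one))=E'(\zeta y'+b'),\qquad y'_j>0,\qquad\sum c_j^2y'_j=1 .
\]

Let $s_0\in S$ be the conformal limit of this disk as $\im\zeta\to\infty$. Its half-infinite cylinders give coordinates at the nodes, for which $E'(z')=\Pi(z',s_0)$. By \S\ref{sec:plumb}, on the Kobayashi ball of any fixed radius about $iy\one$ we can write
\[
F\circ E=\Pi(\beta,s)
\]
once $y$ is large.

\textit{The defect at infinity.} For real $b$, put
\[
\epsilon(\zeta,b)=1/\Ext_\mu\bigl(F(E(\zeta\one+b))\bigr)-\im\zeta .
\]
This is superharmonic in $\zeta$. It is at least $-\im\zeta$. It is also at least $-\max|b_i|$, since $\log\Ext_\mu$ is $2$-Lipschitz. By the minimum principle, $\epsilon\geq0$.

We claim that $\epsilon(iy,b)\to0$ as $y\to\infty$, uniformly for bounded $b$. At $z=iy\one+b$ we have $s\to s_0$. So there is a quasiconformal map $E'(\beta)\to\Pi(\beta,s)$, with dilatation tending to one, that is conformal outside a set of bounded flat area. Use it to transport the flat metric, and take the smallest conformal metric above the result. In this metric $\mu$ has length at least one, and the area is $\sum c_j^2\im\beta_j+o(1)$. Hence
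\[
\epsilon(iy,b)\leq\sum c_j^2\,\im\bigl(\beta_j(iy\one+b)-\beta_j(iy\one)\bigr)+o(1).
\]
Each $\im\beta_j$ is positive and pluriharmonic on the polydisk of radius $y/2$ about $iy\one$, and is $O(y)$ at the center. So its second derivatives near the center are $O(1/y)$. Therefore $\epsilon(iy,b)+\epsilon(iy,-b)\leq o(1)$, which proves the claim.

\textit{Removing the defect.} The number $\epsilon(iy,b)$ is at least the Poisson integral of $\epsilon(\cdot,b)$ over the line $\im\zeta=1$. So there are integers $k$ for which the integral of $\epsilon(x+i,b)$ over $[k,k+1]\times[0,1]^n$ is arbitrarily small. Translate $z$ by $k\one$, and compensate by twists about the curves of $\mu$ in the target. In the limit we get a map, again called $F$, with $\epsilon(\zeta,b)=0$ for $b\in[0,1]^n$ and $\zeta$ in a segment. By the minimum principle this holds for all $\zeta\in\HH$.

By Gardiner's formula and strict convexity, $\zeta\mapsto F(E(\zeta\one+b))$ is now the disk of a differential $q'_b$ with horizontal foliation $\mu$. As $\zeta=iy\to\infty$, the distance between any two of these rays tends to zero. The extremal length of a core curve along such a ray is asymptotic to the reciprocal of the modulus of its cylinder. So the cylinders of all the $q'_b$ have the same moduli. They have the same heights, and hence the same circumferences.

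The rays also have the same conformal limit $s_0$. A differential on $s_0$ made of half-infinite cylinders with prescribed circumferences is unique (\cite[\S23]{St}). So the $q'_b$ differ only by twisting their cylinders.

\textit{Linearity.} We have shown that, for large $y$ and at the points of $iy\one+[0,1]^n$,
\[
s=s_0,\qquad\im\beta=yy',\qquad\sum_i\partial\beta/\partial z_i=y' .
\]
The first and third identities extend by holomorphy. So $\beta(z+iy\one)-iyy'$ is independent of $y$ once $y\geq C(1+|z|)$, and it defines an entire extension of $\beta$. This extension satisfies $\im\beta_j\geq-C'(1+|z|)$, so it is affine. Thus $\beta=Az+b'$, where $A$ and $b'$ are real by the second identity.

For any $z\in\HH^n$ and large $y$, the point $yz$ lies in a ball on which $\beta$ is defined and has positive imaginary parts. So $A\,\im z$ has positive entries. This gives the conditions on $A$, and the formula extends to $\HH^n$ by the identity theorem.
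\end{proof}

\subsection{Step 6: Freeing the circumferences}

\begin{prop}\label{prop:linear}
Let $F$ satisfy the conclusion of Proposition \ref{prop:affine}. Then there is a real linear map $\Lambda$, from the periods near $q^0$ to the periods of a stratum of $Q\T'$, such that $F\circ\pi=\pi\circ\Lambda$.
\end{prop}

\begin{proof}
We identify differentials with their periods. Let $Z_k$ be the affine space of periods $(a,w)$ with $a_j=a^0_j$ for $j>k$. Proposition \ref{prop:affine} gives a real affine map $\Lambda_0$ on $Z_0$. We extend it inductively to real affine maps $\Lambda_k$ on $Z_k$ such that
\begin{equation}\label{eq:ind}
F(\pi(P))=\pi(\Lambda_kP)
\end{equation}
for all $P=(a,w)\in Z_k$ with $a$ real and near $a^0$, and $w\in\HH^n$. For any real affine extension of $\Lambda_0$, the right side is the surface of a Strebel differential, and both sides are real-analytic on this connected set.

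Suppose that $\Lambda_{i-1}$ is given. Fix all coordinates except $w_i$, which we call $w$. We obtain families $q(w)$ and $q'(w)$ in the source and the target, with periods $P_0+wP_1$ and $P_0'+wP_1'$. As $w\to0$, $q(w)$ converges to some $q_0$. By (\ref{eq:ind}) the surfaces $\pi(q'(w))$ converge. The horizontal foliations converge too, so $q'(w)$ converges to some $q_0'$. The circumferences are fixed, so $q_0'\neq0$.

Apply Lemma \ref{lem:log} to both families, with a common $M$. Let $\mathcal Z$ be the analytic germ at $(0,0,q_0,q_0')$ consisting of the $(s,u,q,q')$ with $(s,q)\in\mathcal Y$, $(s,q')\in\mathcal Y'$ and
\begin{gather*}
\widetilde P(s,q)=P_0+s^MP_1-uR,\qquad
\widetilde P'(s,q')=P'_0+s^MP'_1-uR',\\
F(\pi q)=\pi q' .
\end{gather*}
By part (2) of the lemma, the projection of $\mathcal Z$ to the $(s,u)$-plane is finite. By part (1), $\mathcal Z$ contains the curve
\[
w\longmapsto\bigl(w^{1/M},\,w\log w,\,q(w),\,q'(w)\bigr).
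\]
This curve lies in one irreducible component. Its projection lies in no germ of an analytic curve, because $\log s$ is not a Puiseux series. So the component has dimension two, and its finite projection is open. Varying $u$ with $s$ fixed, we conclude that for each small $w$ and all sufficiently small $c\in\C$,
\begin{equation}\label{eq:new}
F\bigl(\pi(P_0+wP_1+cR)\bigr)=\pi(P'_0+wP'_1+cR') .
\end{equation}

The pair $(R,R')$ may depend on the coordinates that we fixed. But $P_1$ and $P_1'$ do not, so by part (3) it takes only countably many values. Choose a value that occurs on a set of positive outer measure. By the remark after Lemma \ref{lem:log}, $Z_i=Z_{i-1}+\C R$. Define
\[
\Lambda_i(P+cR)=\Lambda_{i-1}P+cR' .
\]
This map is real, since $iR$ and $iR'$ are real. By (\ref{eq:new}) with $c\in i\R$, and Fubini's theorem, (\ref{eq:ind}) holds for $\Lambda_i$ on a set of positive measure. By analyticity it holds throughout. This completes the induction.

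Put $\Lambda=\Lambda_n$. By holomorphy, (\ref{eq:ind}) holds on a full neighborhood of $q^0$. It remains to show that the constant term $b$ of $\Lambda$ vanishes. Scaling a differential does not change its surface. So for small real $t$, the Strebel differentials with periods $\Lambda(P(q^0))+tb$ all lie on $F(\pi q^0)$. They have the same horizontal foliation, so they coincide. Hence $b=0$.
\end{proof}

\subsection{Step 7: Continuation}

\begin{prop}\label{prop:rigid}
A holomorphic map $\T\to\T'$ that preserves $q^0$ is a covering construction.
\end{prop}

\begin{proof}
By Theorem \ref{thm:isol}, it is enough to prove this for a limit of translates. So let $F$ be as in Proposition \ref{prop:linear}. Let $I\subset\Q$ be the closed set of differentials that $F$ preserves. For $q\in I$, let $\Sigma(q)$ be the differential of the same area with $F\circ D_q=D_{\Sigma(q)}$. The map $\Sigma$ is continuous and commutes with $GL_2^+(\R)$.

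The real linear map $\Lambda$ also commutes with $GL_2^+(\R)$. So $I$ contains a neighborhood of $q^0$, on which $F^*(\Lambda q)$ is a positive multiple of $q$. This multiple is holomorphic, hence constant. Thus $\Sigma$ is a constant multiple of $\Lambda$ there.

Consider the interior points of $I$ near which $\Sigma$ is holomorphic, and let $U$ be the component of this open set containing $q^0$. Let $\Q'$ be the stratum of $\Sigma(q^0)$. Then $\Sigma(U)\subset\overline{\Q'}$, and $\Sigma^{-1}(\Q')$ is dense in $U$.

On $U\cap\Sigma^{-1}(\Q')$, the map $\Sigma$ is locally real linear in period coordinates. Indeed, equivariance gives $d\Sigma_P(P)=\Sigma(P)$ and $d\Sigma_P(\bar P)=\overline{\Sigma(P)}$. The antiholomorphic derivative of the second identity shows that $d\Sigma$ is real, and so constant.

Suppose that $q_1\in\partial U\cap\Q$, and first that $\Sigma(q_1)\in\Q'$. Near $(q_1,\Sigma(q_1))$, the part of the graph of $\Sigma$ lying in $\Q\times\Q'$ is the real-analytic set
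\[
\{\,\pi q'=F(\pi q),\ \ v_{q'}=dF(v_q),\ \ \|q'\|=\|q\|\,\}.
\]
Its dimension is at most that of $\Q$. In a convex coordinate neighborhood, it contains the whole of each linear graph given by $\Sigma$ on $U$. An analytic set has locally finite volume, so only finitely many such graphs come close to $(q_1,\Sigma(q_1))$, and one of them passes through this point. Then $q_1\in U$, a contradiction.

So $\Sigma$ maps $\partial U\cap\Q$ into the analytic set $\overline{\Q'}\setminus\Q'$. Take a holomorphic function $f$ near $\Sigma(q_1)$ that vanishes on this set, but not at the image of some nearby point of $U$. Extend $f\circ\Sigma$ by zero outside $U$. By Rad\'o's theorem it is holomorphic on a ball about $q_1$. So $U$ contains the complement of a proper analytic subset of the ball. Then the ball lies in $I$, and $\Sigma$ is holomorphic on it by Riemann's extension theorem. Again $q_1\in U$.

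Since $\Q$ is connected, $U=\Q$. By continuity $F$ preserves every differential. Any two points of $\T$ lie on a disk, so $F$ is an isometric embedding. By \cite{BS} it is a covering construction.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:schwarz}]
We may assume that $\dim\T'\geq1$. Let $\mathcal F$ be the class of holomorphic maps from $\T$ to Teichm\"uller spaces of dimension at most $\dim\T'$ that are not covering constructions. There are finitely many such targets. Let $\mathcal E$ be the set of unit-area differentials preserved by some member of $\mathcal F$. It is invariant under $\Mod$ and $g_t$.

Suppose that $F_k\in\mathcal F$, that $q_k\to q$ have unit area, and that $\delta_{F_k}(q_k)\to0$. Pass to a subsequence with a fixed target. Lemma \ref{lem:limit} gives a map that preserves $q$. It lies in $\mathcal F$: in the first case by Theorem \ref{thm:isol}, and in the second because the target surface has punctures. So $q\in\mathcal E$.

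It follows that $\mathcal E$ is closed, and that $\sup_{F\in\mathcal F}\|dF(v_q)\|$ is bounded away from $1$ on compact subsets of its complement. A partition of unity on moduli space gives an invariant continuous upper bound $c\leq1$ with $c<1$ off $\mathcal E$.

By Proposition \ref{prop:rigid}, the closed invariant set $\mathcal E$ misses the unit-area multiple of $q^0\in\Q$. By ergodicity it has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa<1$ be the mean of $c$ for the Masur--Veech measure. By the ergodic theorem, for almost every $q$ and all $F\in\mathcal F$,
\[
d\bigl(F(\pi q),F(\pi g_tq)\bigr)\leq\int_0^tc(v_{g_sq})\,ds=\kappa t+o(t).
\]
The measure $m$ is locally the product of the Lebesgue measures on the vertical and horizontal foliations. Let $\mathcal G$ be the set of uniquely ergodic maximal laminations that correspond to the vertical foliation of some such $q$. It has full measure (\cite{Ma2}).

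Let $\lambda\in\mathcal G$. Any two Teichm\"uller rays determined by $\lambda$ stay at bounded distance (\cite{Ma1}). Every grafting ray determined by $\lambda$ is asymptotic, after reparametrization, to one of them (\cite[Theorem 1.1]{Gu2}). Since $F$ does not increase distances, the bound passes to all these rays.
\end{proof}

\end{document}
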